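\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,parskip}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\capa}{\operatorname{cap}}

\begin{document}
\title[Ruelle spectrum of analytic Anosov flows]{Sharp lower bounds for the Ruelle spectrum of analytic Anosov flows and geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An analytic Anosov flow in dimension $n$ has $O(r^n)$ Ruelle resonances in a disc of radius $r$. We prove that every transitive analytic Anosov flow has arbitrarily small time changes which attain this bound, and that the exponent $n$ is attained by the geodesic flows of a dense set of analytic Anosov metrics, in every dimension. The proof combines potential theory with complex deformations that absorb all but one or two closed orbits.
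\end{abstract}

\maketitle

\section{Introduction and statement}

The fine asymptotics of correlations in a hyperbolic system are governed by its Ruelle resonances. For analytic systems, upper bounds on their number go back to Ruelle \cite{Ru}. Lower bounds are much harder, because the operators involved are far from normal. Bandtlow and Naud \cite{BN} showed that the exponent in the upper bound is optimal for a dense set of expanding circle maps, and proposed Anosov maps and flows as the next cases to study. This paper deals with flows.

Let $X$ be an analytic Anosov vector field on a closed connected analytic manifold $\M$ of dimension $n$. For a primitive closed orbit $\gamma$, let $\ell_\gamma$ be its period and $P_\gamma$ its linearised Poincar\'e map. The dynamical determinant
\[
d_X(s)=\exp\Big(-\sum_\gamma\sum_{k\geq1}\frac{e^{-sk\ell_\gamma}}{k\,|\det(I-P_\gamma^k)|}\Big),\qquad \Re s\gg1,
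\]
extends to an entire function, whose zeros are the Ruelle resonances of $X$ \cite{GLP,DZ,DG}. By work of Rugh \cite{Rg} and Fried \cite{Fr}, in the form given in \cite[Theorem 1]{BJ},
\begin{equation}\label{upper}
\log|d_X(s)|\leq C(1+|s|)^n .
\end{equation}
Hence the number $N_X(r)$ of resonances in $\{|s|\leq r\}$, counted with multiplicity, is $O(r^n)$.

The known lower bounds are far from this. For a general flow one has $N_X(r)\geq cr^\delta$ for each $\delta<1$ and large $r$, by Jin--Zworski \cite{JZ} and Jin--Tao \cite{JT}. For pinched contact flows the first band of Faure and Tsujii \cite{FT} gives $cr^{(n+1)/2}$. Algebraic examples do not indicate that $n$ is the right exponent. The constant suspension of a cat map has exponent $1$, and the geodesic flow of a hyperbolic $m$-manifold has exponent $m+1$, whereas $n=2m-1$. Indeed it is suggested in \cite{BJ} that the bounds of that paper could be improved in general, and this was done in Gevrey classes in \cite{J2}.

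We show that in the analytic class no improvement is possible near any transitive flow. Recall that polar subsets of the real line have Hausdorff dimension zero.

\begin{thm}\label{main1}
Let $X$ be a transitive analytic Anosov vector field in dimension $n$. There is a closed orbit $\gamma$ such that, for every analytic function $v\geq0$ with zero set $\gamma$, the time changes $X/(1+wv)$, $w\geq0$, have counting functions $N_w$ with the following properties.
\begin{enumerate}
\item For all $w$ outside a polar set,
\[
0<\limsup_{r\to\infty}\frac{N_w(r)}{r^n}<\infty .
\]
\item For almost every $w$ and all large $r$, we have $N_w(r)\geq r^n(\log r)^{-21n}$.
\end{enumerate}
\end{thm}

Such functions $v$ always exist. A time change of a geodesic flow is in general no longer a geodesic flow, but the exponent can also be reached by varying the metric alone.

\begin{thm}\label{main2}
Let $(Y,g)$ be a closed connected analytic Riemannian manifold of dimension $m\geq2$ whose geodesic flow is Anosov, for instance one of negative curvature. There are an analytic function $v$ on $Y$ and $w_1>0$ such that the geodesic flows of the metrics $e^{2wv}g$, $-w_1<w<w_1$, have counting functions $N_w$ with the following properties.
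\begin{enumerate}
\item For all $w$ outside a polar set,
\[
\limsup_{r\to\infty}\frac{\log N_w(r)}{\log r}=2m-1 .
\]
\item For a dense set of $w$, we have $N_w(r)=r^{2m-1+o(1)}$ as $r\to\infty$.
\end{enumerate}
\end{thm}

Thus metrics with the maximal exponent are dense, in the analytic topology, in every conformal class of Anosov metrics. For $m\geq3$, arbitrarily small conformal changes of a hyperbolic metric raise the exponent from $m+1$ to $2m-1$. The examples above show that exceptional parameters occur in both theorems. We do not prove that $\limsup N_w(r)/r^n>0$ in Theorem \ref{main2}, and our method says nothing about resonances in fixed strips.

The use of potential theory to propagate a lower bound through a holomorphic family is due to Christiansen \cite{Ch}. It was brought to dynamics in \cite{BN}, and extended to Anosov diffeomorphisms by J\'ez\'equel \cite{J1}, who settled the case of the two-torus. These works need a solvable model in the same connected family, namely Blaschke products or their analogues on the torus \cite{SBJ}. No such model is available for a general flow or metric.

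We find a substitute inside every flow. For non-real $w$, a closed orbit acquires a complex period whose imaginary part measures the time spent away from $\gamma$. At high frequency this acts like the complex absorbing potentials of scattering theory, and only $\gamma$ survives. The determinant of a single orbit is an explicit product of order $n$, see \cite[\S3]{J2}. To justify the comparison, in a region where the series over closed orbits diverges, we induce on a complex neighbourhood of $\gamma$ whose size is a negative power of $|s|$. This costs a logarithm, which for time changes is removed by a Phragm\'en--Lindel\"of argument. The cross maps and the operators built from them are those of Rugh and Fried.

Section \ref{sec:orbits} continues closed orbits to complex parameters and cuts them into excursions. Section \ref{sec:absorb} compares the determinant with that of the surviving orbits. Section \ref{sec:pot} gathers the potential theory. In Section \ref{sec:families} we obtain lower bounds for complexified time changes and metrics, and in Section \ref{sec:proof} we return to real parameters.

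\section{Complex orbits and their excursions}\label{sec:orbits}

Let $\varphi_t$ be the flow of a transitive analytic Anosov field $X$, and put $\nu=n-1$. We use Bowen's coding \cite{Bo}, with transversals chosen analytic as in \cite{Fr}. It provides a subshift of finite type $(\Sigma,\varsigma)$, a H\"older roof $\mathsf r>0$, and a H\"older map $\pi:\Sigma\to\M$ with
\[
\pi(\varsigma u)=\varphi_{\mathsf r(u)}(\pi u).
\]
The set $\pi(\Sigma)$ is a finite union of disjoint compact rectangles lying in analytic transversal discs, and every orbit is coded by some sequence. Moreover there is a closed nowhere dense set $\Delta$, swept out by the boundaries of the rectangles, with the following property. A closed orbit which is not contained in $\Delta$ is disjoint from $\Delta$, and is coded by exactly one orbit of $\varsigma$, which is periodic and runs through it once.

We fix the following data.
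\begin{itemize}
\item One or two closed orbits $\gamma_i\not\subset\Delta$, called \emph{marked}, with the same period. We rescale time so that this period is $1$. Let $u^i$ be a sequence coding $\gamma_i$, and $p_i=\pi(u^i)$.
\item An analytic family of vector fields $X_w$, for $w$ near $0$, with $X_0=X$ and $X_w=X$ along the marked orbits.
\item An analytic function $v\geq0$ on $\M$ which vanishes identically on an arc of orbit if and only if the arc lies on a marked orbit.
\end{itemize}
The letters $C,c$ denote positive constants which depend on these data and on the choices made below, but never on the parameters $J,s,\mu,w$.

\subsection{Links and chains}
Write points of $\C^\nu$ as $(x,y)$, where $x$ has the stable and $y$ the unstable dimension. Put $|(x,y)|=\max(|x|,|y|)$, with Hermitian norms on the factors, and let $\B$ be the closed unit ball. Fix an adapted metric on $\M$, analytic coordinates on each disc, and a small $\rho>0$.

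The \emph{standard chart} at $q\in\pi(\Sigma)$ is an affine chart of the disc, centred at $q$. Its coordinate planes are the projections along $X$ of the stable and unstable spaces at $q$, and unit vectors in them have adapted length $\rho$. At $p_i$ we also have a \emph{marked chart}, centred at $p_i$, in which the local stable and unstable manifolds of the return map of $X_w$ are $\{y=0\}$ and $\{x=0\}$. By the stable manifold theorem it can be taken holomorphic in $w$, real for real $w$, and tangent to the standard chart when $w=0$. For a large integer $N$, define the \emph{windows}
\[
W_i=\{u\in\Sigma: u_k=u^i_k\text{ for }|k|\leq N\}.
\]
We may assume that $\pi(W_i)\cap\Delta=\emptyset$. At a point of $\pi(W_i)$ we allow either its standard chart or the marked chart of $p_i$.

Let $q$ and $q'=\varphi_t(q)$ lie in $\pi(\Sigma)$, with $0<t\leq\max(1,\max\mathsf r)$. Such times are bounded below. The holonomy $F$ of $X_w$ along this arc, read in charts at $q$ and $q'$, is called a \emph{link}. Given $\epsilon>0$, choose first $\rho$ small, and then $N$ large and $w_0$ small. By compactness and continuity of the splitting, every link is then holomorphic on $2\B\times\{|w|<w_0\}$. For each $w$ it is $\epsilon$-close in $C^1$ to a linear map $\operatorname{diag}(A,B)$ with $\|A\|,\|B^{-1}\|\leq\theta_0$, where $\theta_0<1$ does not depend on $\epsilon$. The flight time $\tau$, and the integral $V$ of $v$ along the flight, are holomorphic and uniformly bounded in $C^1$, and $\Re\tau\geq c$.

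If $\epsilon$ is small, we can solve $F(x,y)=(x',y')$ for $y$ by the contraction principle. For points of $\B$, this relation is then equivalent to
\[
(x',y)=\Cc(x,y')=\big(\Phi(x,y'),\Psi(x,y')\big),
\]
where the \emph{cross map} $\Cc:\B\to\theta\B$ is holomorphic and $\theta$-Lipschitz, for a fixed $\theta<1$. We regard $\tau$ and $V$ as functions of $(x,y')$. A \emph{chain} is a sequence of links in which consecutive links use the same chart at their common end.

\begin{lem}\label{chains}
The following holds for $|w|<w_0$. All objects are holomorphic in $w$, and real for real data.
\begin{enumerate}
\item For a chain $F_0,\dots,F_{L-1}$ and $(x_0,y_L)\in\B$, the equations $F_k(x_k,y_k)=(x_{k+1},y_{k+1})$ have a unique solution in $\B$. The cross map $(\Phi,\Psi):(x_0,y_L)\mapsto(x_L,y_0)$ is $\theta$-Lipschitz with values in $\theta\B$. The sums $\tau,V$ over the links are $C$-Lipschitz, bounded by $CL$, and $\Re\tau\geq cL$. The function $j=\pm\det\partial_{y_L}\Psi$ satisfies $0<|j|\leq1$. We choose the sign which makes it positive for real data.
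\item Let $\Cc_1,\dots,\Cc_L$ be the cross maps of chains which follow each other cyclically. The equations $(x_{k+1},y_k)=\Cc_k(x_k,y_{k+1})$, $k\in\mathbb Z/L\mathbb Z$, are the fixed point equations of a $\theta$-contraction $\mathcal G$ of $\B^L$. At the fixed point, put
\[
\A=\frac{j_1\cdots j_L}{\det(I-D\mathcal G)} .
\]
Then $|\A|\leq C^L$. For real $w$ we have $\A=|\det(I-P)|^{-1}$, where $P$ is the linearised Poincar\'e map of the corresponding closed trajectory of $X_w$.
\end{enumerate}
\end{lem}

\begin{proof}
In cross form, the equations in (1) are also a fixed point problem for a $\theta$-contraction. Change the data by $\delta$, and let $\delta_k$ be the size of the change in $(x_k,y_{k+1})$. Then $\delta_k\leq\theta\max(\delta_{k-1},\delta_{k+1})$, with the convention $\delta_{-1}=\delta_L=\delta/\theta$. Hence $\delta_k\leq\theta^{\min(k,L-1-k)}\delta$, which gives the Lipschitz bounds and $|j|\leq1$. The graph of the derivative $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ of the composed map is parametrised by $(dx_0,dy_L)$. Therefore $d$ is invertible and $\partial_{y_L}\Psi=d^{-1}$.

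In (2), the eigenvalues of $D\mathcal G$ have modulus at most $\theta$. So $\det(I-D\mathcal G)$ has modulus at least $(1-\theta)^{\nu L}$, and is positive for real $w$. For each chain consider the linear forms
\[
e^s=dx'-a\,dx-b\,dy,\qquad e^u=dy'-c\,dx-d\,dy .
\]
Taken over the whole cycle, they form a system with determinant $\pm\det(I-P)$. The rows of $I-D\mathcal G$ are $dx'-d\Phi=e^s-bd^{-1}e^u$ and $dy-d\Psi=-d^{-1}e^u$. Hence $|\det(I-D\mathcal G)|=|j_1\cdots j_L\det(I-P)|$.
\end{proof}

The visits of a closed orbit $\gamma$ of $X$ to $\pi(\Sigma)$ give a cyclic chain whose length is comparable to $\ell_\gamma$. It defines holomorphic functions $\tau_\gamma(w)$ and $V_\gamma(w)$, and its $k$-fold repetition defines $\A_{\gamma,k}(w)$. Decrease $w_0$ if necessary. By structural stability and uniqueness of the fixed point, for real $w$ we obtain in this way each primitive closed orbit of $X_w$ exactly once. Any other cyclic chain which $\gamma$ follows inside $\frac12\B$ gives the same functions, since it does so for real $w$.

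The number of closed orbits grows at most exponentially. Therefore the series in
\begin{equation}\label{Ddef}
\D(s,\mu,w)=\exp\Big(-\sum_\gamma\sum_{k\geq1}\frac{\A_{\gamma,k}(w)}{k}\,e^{-k(s\tau_\gamma(w)+\mu V_\gamma(w))}\Big)
\end{equation}
converges absolutely, and is bounded, for $|w|<w_0$ and $\Re s\geq C(1+|\Im s|+|\mu|)$. For real $w$ we have $\D(s,0,w)=d_{X_w}(s)$.

\subsection{Excursions}
A \emph{loop} is the block of symbols read between two consecutive visits to $\bigcup W_i$, together with the windows at its two ends. Loops with matching windows can be concatenated freely. By the properties of $\Delta$, primitive cyclic words in loops correspond bijectively to the primitive closed orbits whose code visits a window.

The sequence $u^i$ repeats a single loop $0_i$, which we call \emph{trivial}. To it we attach one link, the return map at $p_i$ in the marked chart. Its cross map satisfies $\Phi(0,y')=0$ and $\Psi(x,0)=0$, so
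\begin{equation}\label{trivial}
|\Phi(x,y')|\leq\theta|x|,\qquad|\Psi(x,y')|\leq\theta|y'|,\qquad\tau(0,0)=1,\qquad V(0,0)=0 .
\end{equation}
A nontrivial loop $b$ of $|b|$ steps, from $W_i$ to $W_{i'}$, can be extended by $u^i$ on the left and by $u^{i'}$ on the right. To $b$ we attach the chain of $|b|$ links along the resulting orbit, with marked charts at the ends and standard charts in between. Since $\pi$ is H\"older and $N$ is large, every orbit whose code contains $b$ follows this chain inside $\frac12\B$.

Now let $J\geq1$ be an integer. An \emph{excursion} is a word $0_i^J\,\beta\,0_{i'}^J$, where the word $\beta$ begins and ends with nontrivial loops and contains no $2J$ consecutive trivial loops. Let $\Gamma_J$ be the directed graph whose vertices are the marked orbits and whose edges are the trivial loops and the excursions.

Cut a cyclic word at each position which is both preceded and followed by $J$ trivial loops. If there is such a position, the pieces form a closed path in $\Gamma_J$. Conversely, cutting the word of a closed path in $\Gamma_J$ gives back that path. Thus the primitive closed orbits fall into two classes: those corresponding bijectively to primitive cycles of $\Gamma_J$, and the others, which we call \emph{residual}.

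The \emph{defect} $\df(e)$ of a word $e$ is the sum of $|b|$ over its nontrivial loops, and $n_0(e)$ is its number of trivial loops. For a closed orbit which visits no window, put $\df(\gamma)=\lceil\ell_\gamma\rceil$ and $n_0(\gamma)=0$. For an excursion, $\tau_e(w)$ and $V_e(w)$ denote the values of $\tau$ and $V$ at the data $(0,0)$.

\begin{lem}\label{excursions}
Let $e$ range over the excursions and the residual orbits.
\begin{enumerate}
\item The chain of $e$ has at most $CJ\df(e)$ links, and at most $e^{CJq}$ of the $e$ have defect $q$.
\item $V_e(0)\geq c\df(e)$.
\item $|\tau_e(w)-n_0(e)|\leq C\df(e)$ for $|w|<w_0$.
\item The cross map of an excursion takes values in $\theta^J\B$.
\end{enumerate}
\end{lem}

\begin{proof}
There are at most $\df(e)+1$ maximal runs of trivial loops, each of length at most $2J$. This gives (1). By \eqref{trivial}, along such a run $x$ decays geometrically from the left end and $y$ from the right end. This gives (4). It also shows that the sum of $|\tau-1|$ over a run is bounded, which gives (3).

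The continuous function $u\mapsto\int_0^{\mathsf r(u)}v(\varphi_t\pi u)\,dt$ vanishes only on the $\varsigma$-orbits of the $u^i$. The sequences whose step at time $0$ belongs to a trivial loop form an open set containing these orbits. Hence each step outside the trivial loops contributes at least $c$ to the integral of $v$. This proves (2) for residual orbits. For an excursion, extend the code by $u^i$ and $u^{i'}$. The coded orbit has $x=0$ at the start and $y=0$ at the end, so it is the solution with data $(0,0)$, and the same argument applies.
\end{proof}

\section{Absorption and the spectrum of the marked orbits}\label{sec:absorb}

Fix $w$ with $|w|<w_0$. By \eqref{trivial}, the derivative at $0$ of the cross map of $0_i$ is block diagonal. Let $\lambda_i=(\lambda_{i,1},\dots,\lambda_{i,\nu})$ be its eigenvalues, those of the $x$ block first, so that $c\leq|\lambda_{i,l}|\leq\theta$. Let $j_i$ be the value of its function $j$ at $0$.

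We use indices $\ba=(i,\alpha,\beta)$, where $\alpha$ and $\beta$ are multi-indices for $x$ and $y$. Put $|\ba|=|\alpha|+|\beta|$ and
\[
\Lambda_\ba=j_i\,\lambda_i^{(\alpha,\beta)},\qquad S(R)=\sum_\ba\log^+\big(e^R|\Lambda_\ba|\big).
\]
The contribution of the marked orbits to $\D$ is $\prod_\ba(1-e^{-s}\Lambda_\ba)$.

\begin{lem}\label{model}
There are $a,c_0>0$ such that the following holds for large $R$. We have $S(R)\geq2aR^n$. Every segment of length $2\pi$ on the line $\Re s=-R$ contains a point with
\begin{equation}\label{good}
|1-e^{-s}\Lambda_\ba|\geq c_0R^{-\nu}\quad\text{for all }\ba .
\end{equation}
At such a point, $\sum_\ba\log|1-e^{-s}\Lambda_\ba|\geq S(R)-CR^\nu\log R$.
\end{lem}

\begin{proof}
Each index with $|\ba|\leq cR$ contributes at least $R/2$ to $S(R)$, which gives the first claim. Put $z_\ba=e^{-s}\Lambda_\ba$. At most $CR^\nu$ indices have $|z_\ba|\geq1/2$, and each violates \eqref{good} on a subset of the segment of length at most $Cc_0R^{-\nu}$. This gives the second claim if $c_0$ is small. For these indices, \eqref{good} implies $|1-z_\ba|\geq cR^{-\nu}\max(1,|z_\ba|)$. For the others $\log|1-z_\ba|\geq-2|z_\ba|$, and the sum of these $|z_\ba|$ is $O(R^\nu)$.
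\end{proof}

We say that $(s,\mu,w)$ is \emph{$J$-absorbing} if
\begin{equation}\label{absorb}
\Re\big(s\tau_e(w)+\mu V_e(w)\big)\geq C_0J\df(e)
\end{equation}
for all excursions and residual orbits $e$. Here $C_0$ is a large constant, fixed in the next proof. We write
\[
h=\theta^{J/(2\nu+1)},\qquad T=1+|s|+|\mu| .
\]

\begin{propo}\label{local}
There are $J_0,R_0$ with the following property. Let $J\geq J_0$, and let $(s,\mu,w)$ be $J$-absorbing, with $\Re s=-R\leq-R_0$. Assume that $\D(\cdot,\mu,w)$ extends to an entire function.
\begin{enumerate}
\item If $Th\leq R$, then $\log|\D(s,\mu,w)|\leq S(R)+CR^\nu(Th+\log R)$.
\item If $h\leq T^{-3\nu-4}$ and \eqref{good} holds, then $\log|\D(s,\mu,w)|\geq S(R)-CR^\nu\log R$.
\end{enumerate}
\end{propo}

\begin{proof}
\emph{Step 1: small coordinates.} In each marked chart make unitary changes of $x$ and of $y$ so that the linear part of the cross map of $0_i$ becomes upper triangular. Then write the $l$-th coordinate as $h^{\nu+l}\zeta_l$, for $1\leq l\leq\nu$. The entries above the diagonal become $O(h)$. On bounded sets of $\zeta$, the nonlinear terms become $O(h^{2\nu+2}/h^{2\nu})$. So the cross map of $0_i$ is now
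\[
\zeta\mapsto(\lambda_{i,l}\zeta_l)_l+O(h).
\]
By Lemma \ref{excursions}(4), the cross map of an excursion is $O(\theta^J/h^{2\nu})=O(h)$. From now on $x,y$ denote the two groups of rescaled coordinates.

To each edge $e$ of $\Gamma_J$ attach the weight $g_e=j\,e^{-s\tau-\mu V}$, where $j,\tau,V$ are the functions of Lemma \ref{chains}(1) for its chain. On bounded sets,
\begin{equation}\label{weights}
g_{0_i}=e^{-s}j_i\,e^{O(Th)},\qquad\sum_{e\text{ excursion}}\sup|g_e|\leq e^{CTh}\sum_{q\geq1}e^{(C-C_0)Jq}\leq he^{CTh},
\end{equation}
if $C_0$ is large. Here we used the Lipschitz bounds for $\tau$ and $V$, Lemma \ref{excursions}(1) and \eqref{absorb}. Let $\mathcal R$ be the part of the double sum in \eqref{Ddef} which comes from residual orbits. For these orbits $|\A_{\gamma,k}|\leq e^{CJk\df(\gamma)}$. So $\mathcal R$ converges absolutely and $|\mathcal R|\leq1$, if $C_0$ is large.

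\emph{Step 2: the operator.} For $\ba=(i,\alpha,\beta)$ and $\bb=(i',\alpha',\beta')$, let $L_{\ba\bb}$ be the coefficient of $x^\alpha y'^{\beta'}$ in the Taylor series of
\[
\sum_{e:\,i\to i'}g_e(x,y')\,\Phi_e(x,y')^{\alpha'}\,\Psi_e(x,y')^{\beta}.
\]
Apply Cauchy's estimates with radii $|\lambda_{i,l}|^{-1/2}$ for $x$ and $|\lambda_{i',l}|^{-1/2}$ for $y'$. On this polydisc the components of $\Phi_e$ are bounded by $|\lambda_{i',l}|^{1/2}e^{Ch}$, and those of $\Psi_e$ by $|\lambda_{i,l}|^{1/2}e^{Ch}$. With $\sigma_\ba=|\Lambda_\ba|^{1/2}e^{Ch|\ba|}$ we get
\begin{equation}\label{entries}
|L_{\ba\bb}|\leq C(1+|e^{-s}|)\,e^{CTh}\sigma_\ba\sigma_\bb .
\end{equation}
If $J_0$ is large then $\sigma_\ba\leq e^{-c|\ba|}$, so $L$ is of trace class on $\ell^2$.

Dropping the excursions, and replacing the cross maps and weights of the trivial loops by their leading terms, gives the diagonal matrix $Z$ with entries $z_\ba=e^{-s}\Lambda_\ba$. When $Th\leq1$ and $\Re s=-R$, the same Cauchy estimates applied to the difference give
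\begin{equation}\label{difference}
|(L-Z)_{\ba\bb}|\leq CTh\,e^R(1+|\ba|)(1+|\bb|)\sigma_\ba\sigma_\bb .
\end{equation}
Indeed, an error $O(h)$ in each component changes a monomial of degree $k$ by at most $Ckh\,e^{Ckh}$ times the supremum of its leading term.

\emph{Step 3: the determinant.} If a holomorphic map $\mathcal G$ sends the closed unit polydisc into its interior, with fixed point $\zeta_*$, and $G$ is holomorphic there, then
\[
\sum_p\big(\text{coefficient of }\zeta^p\text{ in }G\,\mathcal G^p\big)=\frac{G(\zeta_*)}{\det(I-D\mathcal G(\zeta_*))}.
\]
This is the trace formula for weighted composition operators \cite{Ru}.

Expand $\Tr L^k$ over the closed paths $(e_1,\dots,e_k)$ of $\Gamma_J$. The factor belonging to $e_l$ involves only the variables $(x_l,y_{l+1})$, and these groups of variables are disjoint. So the term of a path is the left side above, with $G=\prod g_{e_l}$ and with $\mathcal G$ the map of Lemma \ref{chains}(2) in the new coordinates. It therefore equals $\A\,e^{-s\tau-\mu V}$ for the corresponding closed trajectory. It follows that $\sum_k\frac1k\Tr L^k$ is the non-residual part of the double sum in \eqref{Ddef}. Hence
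\begin{equation}\label{identity}
\D(s,\mu,w)=e^{-\mathcal R}\det(I-L)
\end{equation}
at absorbing points where that sum converges absolutely.

Since $\Re\tau_e\geq0$, condition \eqref{absorb} persists on the ray $s+[0,\infty)$. Since $|\tau_e|\leq CJ\df(e)$, it holds with $C_0-1$ in place of $C_0$ on a neighbourhood of the ray. The right side of \eqref{identity} is holomorphic there. By analytic continuation, \eqref{identity} holds at the given point.

\emph{Step 4: the upper bound.} Let $Q$ be the diagonal matrix with entries $Q_\ba=\sigma_\ba(1+|\ba|)^\nu$. By \eqref{entries}, $L=QKQ$, where $K$ has Hilbert--Schmidt norm at most $Ce^{R+CTh}$. Since $|\Tr\wedge^kL|\leq\|K\|^k\Tr\wedge^kQ^2$, we have
\[
\log|\det(I-L)|\leq\sum_\ba\log\big(1+\|K\|Q_\ba^2\big).
\]
Assume $Th\leq R$. If $C_1$ is large, the indices with $|\ba|>C_1R$ contribute $O(1)$. For each of the remaining $O(R^\nu)$ indices we have $h|\ba|\leq C_1Th$. Its term is then at most $\log^+(e^R|\Lambda_\ba|)+C(Th+\log R)$. This proves (1).

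\emph{Step 5: the lower bound.} Write
\[
\det(I-L)=\det(I-Z)\det\big(I-(I-Z)^{-1}(L-Z)\big).
\]
Conjugate $(I-Z)^{-1}(L-Z)$ by the diagonal matrix with entries $|1-z_\ba|^{1/2}$, which is bounded with bounded inverse. By \eqref{difference}, the moduli of the entries of the resulting matrix have sum at most
\[
CTh\Big(\sum_\ba\Big|\frac{z_\ba}{1-z_\ba}\Big|^{1/2}(1+|\ba|)\,e^{Ch|\ba|}\Big)^2 .
\]
By \eqref{good} we have $|z_\ba/(1-z_\ba)|\leq CR^\nu\min(1,|z_\ba|)$. Splitting the sum at $|\ba|=C_1R$, we bound this expression by $CThR^{3\nu+2}\leq C/T$. It dominates the trace norm, so the second determinant has modulus at least $1/2$ if $R_0$ is large. Now (2) follows from Lemma \ref{model}.
\end{proof}

\section{Tools from potential theory}\label{sec:pot}

Our reference is \cite{Ra}. We write $\capa$ for logarithmic capacity. A Borel set is polar if and only if its capacity is zero, and a countable union of Borel polar sets is polar. Capacity is continuous along increasing sequences of Borel sets. A compact subset $E$ of the real line has Lebesgue measure $|E|\leq4\capa E$.

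\begin{propo}\label{bernstein}
Let $P\neq0$ be a polynomial of degree at most $k$, where $k\geq1$, and let $W\geq1$. For $\epsilon>0$, the set
\[
E=\Big\{w\in[0,W]:|P(w)|\leq\epsilon^k\max_{|z|\leq1}|P(z)|\Big\}
\]
has capacity at most $2W\epsilon$.
\end{propo}

\begin{proof}
We may assume that $E$ is not polar. Its Green function with pole at infinity is $\int\log|z-\xi|\,d\nu_E(\xi)-\log\capa E$, where $\nu_E$ is the equilibrium measure. On the unit disc this is at most $\log(2W/\capa E)$. Bernstein's lemma \cite[\S5.5]{Ra} then gives $1\leq(2W\epsilon/\capa E)^k$.
\end{proof}

Let $U$ be an open disc centred on the real line, and let $E\subset U$ be a compact non-polar set of real numbers. Denote by $\omega_E$ the harmonic measure of $E$ in $U\setminus E$.

\begin{propo}\label{twoconst}
If $f$ is holomorphic with $|f|\leq1$ on $U$ and $|f|\leq\epsilon\leq1$ on $E$, then $|f|\leq\epsilon^{\omega_E}$ on $U\setminus E$. Moreover:
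\begin{enumerate}
\item $\omega_E$ takes values arbitrarily close to $1$ in the upper half of $U$;
\item if $E$ is an interval, then $\omega_E(w)\geq1-C|\Im w|$ near its middle third;
\item if $U$ is the unit disc and $E\subset[-\frac12,\frac12]$, then $\omega_E(i/4)\geq c/\log(C/|E|)$.
\end{enumerate}
\end{propo}

\begin{proof}
The first claim is the two-constants theorem. Item (1) follows from Kellogg's theorem and symmetry, and (2) from Schwarz reflection; see \cite[Chapter 4]{Ra}. For (3), the Green potential in $U$ of normalised Lebesgue measure on $E$ is at most $\log(C/|E|)$ everywhere and at least $c$ at $i/4$. Apply the maximum principle.
\end{proof}

An entire function of integer order can be large without having zeros. The next lemma excludes this for dynamical determinants. Write $M_f(r)=\max_{|s|\leq r}|f(s)|$, and let $N_f(r)$ be the number of zeros of $f$ in this disc.

\begin{lem}\label{zeros}
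Let $f$ be entire, with $\log|f(s)|\leq C(1+|s|)^n$ everywhere and $\frac12\leq|f|\leq2$ on a right half-plane. Then for large $r$,
\[
\log M_f(r)\leq C_f\,r^{9n/10}\big(1+N_f(8r)\big)^{1/10}.
\]
\end{lem}

\begin{proof}
Divide $f(r\zeta)$ by the Blaschke product of its zeros in $\{|\zeta|<8\}$, and let $H$ be the logarithm of the modulus of the quotient. Then $H$ is harmonic and $\log|f(r\zeta)|\leq H(\zeta)\leq Cr^n$. Since $H(2)\geq-\log2$, Harnack's inequality gives $|H|\leq A:=Cr^n$ for $|\zeta-2|\leq4$.

For large $r$ all the zeros have $\Re\zeta\leq1/2$, so each Blaschke factor is bounded below on $\{|\zeta-2|\leq1\}$. Hence $|H|\leq B:=C(1+N_f(8r))$ there. Write $H=\Re\sum b_k(\zeta-2)^k$. Then
\[
|b_k|\leq2\min(B,4^{-k}A)\leq2B^{1/10}A^{9/10}4^{-9k/10}.
\]
Since $3<4^{9/10}$, summing gives the result for $|\zeta|\leq1$.
\end{proof}

By \eqref{upper}, the lemma applies to the determinant of every analytic Anosov flow.

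\section{Complexified time changes and metrics}\label{sec:families}

We first note that a closed immersed analytic curve in a closed analytic manifold is the zero set of an analytic function $v\geq0$. Locally the curve is a finite union of analytic submanifolds, so its ideal sheaf is coherent. By Cartan's Theorem A \cite{Ca} and compactness, finitely many global sections generate this sheaf. Take the sum of their squares.

\subsection{Time changes}
Let $X$ be as in Theorem \ref{main1}. Closed orbits are dense, so there is one, $\gamma$, which is not contained in $\Delta$. We mark it, take any analytic $v\geq0$ with zero set $\gamma$, and use the constant family $X_w=X$. Write $\D(s,\mu)=\D(s,\mu,0)$.

For each $\mu\in\C$, this is the determinant of $X$ with the potential $-\mu v$, and it is entire in $s$ by \cite[Theorem 4]{DG}. It is jointly holomorphic for $\Re s\geq C(1+|\mu|)$. By Hartogs' lemma it is entire on $\C^2$. A time change does not alter the Poincar\'e maps, so
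\begin{equation}\label{lines}
d_{X/(1+wv)}(s)=\D(s,ws)\qquad(w\geq0).
\end{equation}

\begin{propo}\label{time}
There is $K_0$ such that, for all large $R$,
\[
\max_{|s|,|\mu|\leq K_0R}\log|\D(s,\mu)|\geq aR^n .
\]
\end{propo}

\begin{proof}
Fix $s$ satisfying \eqref{good}, with $\Re s=-R$ and $0\leq\Im s\leq2\pi$. The numbers $\tau_e(0)$ and $V_e(0)$ are real. By Lemma \ref{excursions}, for $\Re\mu\geq0$,
\[
\Re\big(s\tau_e(0)+\mu V_e(0)\big)\geq(c\Re\mu-CJR)\df(e).
\]
So $(s,\mu,0)$ is $J$-absorbing as soon as $\Re\mu\geq C_2JR$. Consider the subharmonic function
\[
u(K)=R^{-n}\big(\log|\D(s,KR)|-S(R)\big)
\]
on the region $\mathcal S=\{|K|\geq K_0,\ |\arg K|\leq\pi/4\}$.

For $K\in\mathcal S$ take the least $J$ with $h\leq|K|^{-4}$. Then $J\leq C\log|K|$ and $Th\leq CR|K|^{-3}$. If $K_0$ is large, Proposition \ref{local}(1) applies and gives
\begin{equation}\label{PLup}
u(K)\leq C_3|K|^{-3}+C_3\frac{\log R}{R}\qquad(K\in\mathcal S),
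\end{equation}
with $C_3$ independent of $K_0$. At $K_1=(\log R)^2$ take instead the least $J$ with $h\leq T^{-3\nu-4}$. Then $J\leq C\log R$, so for large $R$ Proposition \ref{local}(2) applies and gives
\begin{equation}\label{PLlow}
u(K_1)\geq-C\frac{\log R}{R}.
\end{equation}

The harmonic function
\[
\phi(K)=-\sqrt2\,C_3\Re K^{-3}-\Re K^{-2}
\]
equals $C_3|K|^{-3}$ on the rays $\arg K=\pm\pi/4$. Fix $K_0$ so large that also $\phi\geq-a$ when $|K|=K_0$.

Suppose that $u\leq-a$ on the arc $\mathcal S\cap\{|K|=K_0\}$. By \eqref{PLup}, the function $u-\phi$ is bounded above on $\mathcal S$, and it is at most $C_3R^{-1}\log R$ on the boundary. The Phragm\'en--Lindel\"of principle gives
\[
u(K_1)\leq-(\log R)^{-4}+C_3\frac{\log R}{R},
\]
which contradicts \eqref{PLlow} for large $R$. Hence $u>-a$ somewhere on the arc. At that point $\log|\D|\geq S(R)-aR^n\geq aR^n$.
\end{proof}

\subsection{Conformal metrics}
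Let $(Y,g)$ be as in Theorem \ref{main2}, let $\M$ be its unit tangent bundle, and let $X$ be the geodesic vector field. Then $n=2m-1$, and $X$ is transitive because it preserves volume. Let $\iota$ be the flip $\xi\mapsto-\xi$. Choose a closed orbit $\gamma_1$ through the open dense set $\M\setminus(\Delta\cup\iota\Delta)$, and mark $\gamma_1$ and $\gamma_2=\iota\gamma_1$. Scale $g$ so that they have length $1$.

Let $v\geq0$ be an analytic function on $Y$ whose zero set is the underlying closed geodesic. A geodesic arc contained in this curve is a piece of $\gamma_1$ or $\gamma_2$, so the lift of $v$ to $\M$ is as required in Section \ref{sec:orbits}. Let $X_w$ be the geodesic field of $e^{2wv}g$, pulled back to $\M$ by $\xi\mapsto e^{-wv}\xi$. Both $v$ and $dv$ vanish on the curve, so $X_w=X$ along the marked orbits. Write $d(s,w)=\D(s,0,w)$.

\begin{propo}\label{metric}
There is $w_1\in(0,w_0)$ with the following property. Let $|w|<w_1$ and $\eta=\Im w>0$, and assume that $d(\cdot,w)$ extends to an entire function. If $t\geq3$ and $\eta t/\log t\geq C$, then
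\[
\max_{|s|\leq2t}\log|d(s,w)|\geq c\Big(\frac{\eta t}{\log t}\Big)^n .
\]
\end{propo}

\begin{proof}
For real $w$, the number $\tau_e(w)$ is the length of a geodesic of $e^{2wv}g$. For a residual orbit, the first variation formula gives $\tau_e'(0)=V_e(0)$. For an excursion there are also boundary terms. By Lemma \ref{excursions}(4), its endpoints lie within $O(\theta^J)$ of the fixed points $p_i,p_{i'}$ for all $|w|<w_0$. By Cauchy's estimate, their derivatives in $w$ are $O(\theta^J)$, and so are the boundary terms. For large $J$, Lemma \ref{excursions}(2) therefore gives $\tau_e'(0)\geq c\df(e)$ in both cases.

By Lemma \ref{excursions}(3) and Cauchy's estimate, $|\tau_e''|\leq C\df(e)$ for $|w|\leq w_0/2$. So there is $w_1$, independent of $J$, such that $\Re\tau_e'\geq c\df(e)$ for $|w|<w_1$. Integrating vertically from the real axis, we get $\Im\tau_e(w)\geq c\eta\df(e)$.

Put $R=c_1\eta t/\log t$. Choose $s=-R-it'$ satisfying \eqref{good}, with $t\leq t'\leq t+2\pi$. Take the least $J$ with $h\leq T^{-3\nu-4}$, so that $J$ is comparable to $\log t$. Then
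\[
\Re\big(s\tau_e(w)\big)=t'\Im\tau_e(w)-R\Re\tau_e(w)\geq(c\eta t-CJR)\df(e).
\]
If $c_1$ is small and $\eta t/\log t$ is large, the point $(s,0,w)$ is $J$-absorbing. The result follows from Proposition \ref{local}(2) and Lemma \ref{model}.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

In both theorems the upper bounds follow from \eqref{upper}. We write $M_w(r)$ for the maximum modulus of the determinant at the real parameter $w$.

\begin{proof}[Proof of Theorem \ref{main1}]
Expand $\D=\sum_kP_k$ in homogeneous polynomials on $\C^2$, and put
\[
\|P_k\|=\max_{|s|,|\mu|\leq1}|P_k(s,\mu)|=\max_{|w|\leq1}|P_k(1,w)| .
\]
By Proposition \ref{time}, for each large $R$ there is $k=k(R)\geq1$ with
\[
\|P_k\|(2K_0R)^k\geq\tfrac12e^{aR^n}.
\]
Fix $W\geq1$ and let
\[
E(R,\epsilon)=\{w\in[0,W]:|P_k(1,w)|\leq\epsilon^k\|P_k\|\}.
\]
By Proposition \ref{bernstein}, this compact set has capacity at most $2W\epsilon$. By \eqref{lines}, $P_k(1,w)$ is the $k$-th Taylor coefficient of the determinant of $X/(1+wv)$. So Cauchy's estimate gives
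\begin{equation}\label{large}
M_w(2K_0R/\epsilon)\geq\tfrac12e^{aR^n}\qquad\text{for }w\in[0,W]\setminus E(R,\epsilon).
\end{equation}

Suppose that $w\in[0,W]$ and $N_w(r)=o(r^n)$. Then $\log M_w(r)=o(r^n)$ by Lemma \ref{zeros}. By \eqref{large}, $w$ belongs to the Borel set
\[
\bigcap_{l\geq1}\ \bigcup_{R_1}\ \bigcap_{R\geq R_1}E(R,1/l),
\]
where $R_1$ and $R$ run over large integers. The union is increasing, so its capacity is at most $2W/l$. The whole set is therefore polar. Since $W$ is arbitrary, this proves (1).

The sets $E(2^j,j^{-2})$ have summable Lebesgue measures. By the Borel--Cantelli lemma and \eqref{large}, for almost every $w$ and all large $j$ we have $\log M_w(2K_0j^22^j)\geq c2^{jn}$. By monotonicity, $\log M_w(r)\geq cr^n(\log r)^{-2n}$ for all large $r$. Lemma \ref{zeros} gives $N_w(r)\geq c_wr^n(\log r)^{-20n}$ for large $r$, which implies (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
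Let $U=\{|w|<w_1\}$. For a large real $s_0$ we can write
\[
d(s,w)=\sum_{k\geq0}c_k(w)(s-s_0)^k\qquad(|s-s_0|<1),
\]
where the $c_k$ are holomorphic and $|c_k|\leq C$ on $U$. For $\varrho,B>0$ consider the relatively closed set
\[
F(\varrho,B)=\{w\in(-w_1,w_1):|c_k(w)|\leq B^kk^{-k/\varrho}\text{ for all }k\geq1\}.
\]
If $E\subset F(\varrho,B)$ is compact and non-polar, Proposition \ref{twoconst} gives
\begin{equation}\label{coeff}
|c_k(w)|\leq C_B^k\,k^{-k\omega_E(w)/\varrho}\qquad(k\geq1,\ w\in U\setminus E).
\end{equation}
In particular, $d(\cdot,w)$ is then entire, of order at most $\varrho/\omega_E(w)$.

(1) Let $\varrho<n$, and suppose that $F(\varrho,B)$ contains a compact non-polar set $E$. By Proposition \ref{twoconst}(1) there is $w\in U$ with $\Im w>0$ and $\omega_E(w)>\varrho/n$. Then $d(\cdot,w)$ has order less than $n$, contradicting Proposition \ref{metric}. So $F(\varrho,B)$ is polar.

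If $\limsup\log N_w(r)/\log r<n$, then $d(\cdot,w)$ has order less than $n$ by Lemma \ref{zeros}. Hence $w$ lies in one of the countably many polar sets $F(\varrho,B)$ with $\varrho<n$ rational and $B\in\N$.

(2) By \eqref{upper}, the sets $F(n,B)$, $B\in\N$, cover $(-w_1,w_1)$. By Baire's theorem, every subinterval contains a compact interval $E$ lying in one of them. It suffices to prove the claim for almost every $w$ in the middle third $E'$ of $E$. Constants may now depend on $E$ and $B$.

Let $j$ be large and $t=2^j$. Fix $w'\in E'$, and put $U'=\{|w-w'|<1/j\}$ and $w_*=w'+i/(4j)$. By \eqref{coeff} and Proposition \ref{twoconst}(2),
\begin{equation}\label{strip}
|c_k|\leq C^kk^{-k(1-C/j)/n}\quad\text{on }U'\qquad(k\geq1).
\end{equation}
Proposition \ref{metric} gives a point with $|s-s_0|\leq3t$ at which $\log|d(s,w_*)|\geq ct^nj^{-2n}$. So for some $k$,
\[
|c_k(w_*)|(6t)^k\geq\tfrac12\exp\big(ct^nj^{-2n}\big).
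\]
Comparing this with $|c_k|\leq C$ and with \eqref{strip}, we find
\[
ct^nj^{-2n-1}\leq k\leq Ct^n .
\]
In particular $k^{1/j}$ is bounded. For a suitable constant $C_4$, the function $f=C_4^{-k}k^{k/n}c_k$ therefore satisfies $|f|\leq1$ on $U'$ and $|f(w_*)|\geq j^{-Ck}$.

Let $E''$ be the set of real $w$ with $|w-w'|\leq1/(2j)$ and $|f(w)|\leq\exp(-C_5k\log^2j)$. If $E''$ is not polar, the two-constants theorem shows that its harmonic measure in $U'$, at the point $w_*$, is at most $C/(C_5\log j)$. By Proposition \ref{twoconst}(3) we get $|E''|\leq j^{-3}$, if $C_5$ is large. For the other real $w$ with $|w-w'|\leq1/(2j)$, Cauchy's estimate gives
\begin{equation}\label{final}
\log M_w\big(2^j\exp(C\log^2j)\big)\geq k\geq c\,2^{jn}j^{-2n-1}.
\end{equation}

Cover $E'$ by $O(j)$ such intervals. Then \eqref{final} fails on a subset of $E'$ of measure $O(j^{-2})$. By the Borel--Cantelli lemma, for almost every $w\in E'$ it holds for all large $j$, and so $\log M_w(r)\geq r^{n-o(1)}$. Lemma \ref{zeros} gives $N_w(r)\geq r^{n-o(1)}$, which completes the proof.
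\end{proof}

\end{document}
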